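\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bbm}{\mathbf{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ub}{\bar u}
\newcommand{\tO}{\widetilde O}
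\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The mean value of the Erd\H os--Hooley Delta function]{The mean value of the Erd\H os--Hooley Delta function, uniformly in the size and the number of the prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be the Erd\H os--Hooley function and let $D(y)$ be its mean value on $[1,y]$. We prove that the sum of $\Delta(n)$ over the $\Psi(x,y)$ integers $n\le x$ with no prime factor above $y$ is asymptotic to
$D(y)\Psi(x,y)+\frac{2\pi(y)}{2\pi(y)-1}\beta\,\Psi(\sqrt x,y)^2$
in the whole range $3\le y\le x$, where $\beta$ is a saddle point. We also prove that $D(y)\ll(\log\log y)^{7/5}$, and that the integers $n\le x$ with any prescribed number of prime factors contribute $O(x(\log\log x)^{2/5})$ to $\sum_{n\le x}\Delta(n)$. This strengthens results of Koukoulopoulos--Tao, La Bret\`eche--Tenenbaum and Martin--Tenenbaum--Wetzer.
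\end{abstract}

\maketitle

\section{Introduction}

The concentration of the divisors of an integer $n$ is measured by the \emph{Erd\H os--Hooley Delta function}
\[
\Delta(n)\coloneqq\sup_{t\in\R}\Delta(n;t),\qquad \Delta(n;t)\coloneqq\#\{d|n: e^t<d\le e^{t+1}\}.
\]
Its applications usually depend on the mean value
\[
D(x)\coloneqq\frac1x\sum_{n\le x}\Delta(n).
\]
Put $\Log x\coloneqq\max\{1,\log x\}$, and let $\Log_j$ be the $j$-fold iterate of $\Log$. Hooley \cite{hooley} showed that $D(x)\ll(\Log x)^{4/\pi-1}$, and Tenenbaum \cite{T85} reduced this to $\exp(O(\sqrt{\Log_2x\Log_3x}))$. Koukoulopoulos and Tao \cite{KT} then proved that
\begin{equation}\label{eq:KT}
D(x)\ll(\Log_2x)^{11/4}.
\end{equation}
The best published bounds are
\begin{equation}\label{eq:known}
(\Log_2x)^{1+\eta-\eps}\ll_\eps D(x)\ll(\Log_2x)^{5/2},
\end{equation}
where $\eta=0.3533\dots$ is the constant of Ford, Green and Koukoulopoulos \cite{FGK}. The lower bound is due to Ford, Koukoulopoulos and Tao \cite{FKT}, and the upper bound to La Bret\`eche and Tenenbaum \cite{BT}.

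Much less is known if one asks for uniformity in the size of the prime factors. Let $\CS(x,y)$ be the set of $n\le x$ that are \emph{$y$-friable}, that is, have no prime factor above $y$. Put $\Psi(x,y)\coloneqq\#\CS(x,y)$ and $u\coloneqq\log x/\log y$, and let $\rho$ be Dickman's function. Martin, Tenenbaum and Wetzer \cite{MTW} proved that
\begin{equation}\label{eq:MTW}
\Log_2y+\frac{\rho(u/2)^2}{\rho(u)}\ll\frac1{\Psi(x,y)}\sum_{n\in\CS(x,y)}\Delta(n)\ll 2^{u+O(u/\log 2u)}e^{O(\sqrt{\Log_2y\Log_3y})}
\end{equation}
for $\log y\ge(\Log_2x)^{5/3+\eps}$. For smaller $y$ they estimated the logarithm of this mean. They left open the extension of \eqref{eq:KT} to friable integers.

Our main result sharpens \eqref{eq:KT} and extends it to every $y$, in the form of an asymptotic formula. Define $\beta=\beta(x,y)>0$ by
\[
\sum_{p\le y}\frac{\log p}{p^\beta-1}=\frac{\log x}2 .
\]

\begin{theorem}[Uniform mean value estimate]\label{main}
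As $x\to\infty$ we have, uniformly for $3\le y\le x$,
\begin{equation}\label{eq:main}
\sum_{n\in\CS(x,y)}\Delta(n)=\Big(D(y)+O\big((\Log_2y)^{2/5}\big)\Big)\Psi(x,y)+\Big(\frac{2\pi(y)}{2\pi(y)-1}+o(1)\Big)\beta\,\Psi(\sqrt x,y)^2 .
\end{equation}
Moreover, for all $y\ge1$,
\begin{equation}\label{eq:75}
D(y)\ll(\Log_2y)^{7/5}.
\end{equation}
\end{theorem}

For bounded $y$ the second term of \eqref{eq:main} dominates. For large $y$ the error in the first term is $o(D(y))$, by \eqref{eq:known}. So \eqref{eq:main} is an asymptotic formula throughout its range. The omitted case $y=2$ is trivial, since $\Delta(2^j)=2$ for $j\ge1$.

The bound \eqref{eq:75} can also be localized according to the number $\omega(n)$ of distinct prime factors.

\begin{theorem}[Local mean value bound]\label{local}
Uniformly for $x\ge1$ and integers $r\ge0$,
\[
\sum_{\substack{n\le x\\ \omega(n)=r}}\Delta(n)\ll x(\Log_2x)^{2/5}.
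\]
\end{theorem}

\begin{rem}
In the range of \eqref{eq:MTW} one has $\beta\sim1$ and $\Psi(x,y)\sim x\rho(u)$; see \cite[Chapter III.5]{T-book}. Theorem \ref{main} then becomes
\[
\frac1{\Psi(x,y)}\sum_{n\in\CS(x,y)}\Delta(n)\sim D(y)+\frac{\rho(u/2)^2}{\rho(u)} .
\]
The last term is $2^{u+O(u/\log2u)}$. Thus the two effects that are multiplied in the upper bound of \eqref{eq:MTW} should be added. The mean stays asymptotic to $D(y)$ until a transition at $u\sim\log D(y)/\log2$.
\end{rem}

\begin{rem}
It is suggested in \cite{FKT} that all $r$ between $(1+\eps)\Log_2x$ and $(2-\eps)\Log_2x$ contribute about equally to $D(x)$. In the model with independent prime factors, that paper bounds each such contribution from below by a constant times $(\Log_2x)^{\eta-\eps}$. Theorem \ref{local} and \eqref{eq:known} show that at least $(\Log_2x)^{0.95}$ values of $r$ are needed to account for a positive proportion of $D(x)$.
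\end{rem}

\begin{rem}
We do not determine the order of $D$, and we do not expect the exponents $7/5$ and $2/5$ to be optimal. By \eqref{eq:known}, the exponents in \eqref{eq:75} and Theorem \ref{local} are within $0.047$ of best possible. A lower bound $D(x)\gg(\Log_2x)^{3/2}$ was announced in a preprint version of \cite{BT} and is quoted in \cite{FKT,MTW}. It does not appear in the published version, and it is incompatible with \eqref{eq:75}.
\end{rem}

\section{Notation}

The symbols $O$, $\ll$, $\asymp$ have their usual meaning, and $c,C$ are positive constants that may change from line to line. The letter $p$ denotes a prime, $\tau$ is the divisor function, and $\Omega$ counts prime factors with multiplicity. We write $n_{\le w}$ and $n_{(w,z]}$ for the parts of $n$ composed of the primes in the indicated ranges. The \emph{dyadic} numbers are $1,2,4,\dots$.

Unless stated otherwise, $y$ is large and $x\ge y$. We put
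\[
T\coloneqq\log\log y,\qquad \ell\coloneqq\log T,\qquad \ub\coloneqq\min\{u,y/\log y\},\qquad M\coloneqq\beta\,\Psi(\sqrt x,y)^2 .
\]
Both $X\lessapprox Y$ and $X=\tO(Y)$ mean $X\ll\ell^{O(1)}Y$. For a random variable $X$ we write $\|X\|\coloneqq(\E X^2)^{1/2}$. Norms with subscripts refer to Lebesgue measure on $\R$.

For a finite positive measure $\mu$ on $\R$ and $v>0$, define the \emph{concentration} and the \emph{local discrepancy}
\[
\Delta_v(\mu)\coloneqq\sup_{|J|=v}\mu(J),\qquad
\nabla_v(\mu)\coloneqq\sup_{|J|=v}\ \sup_{I\subseteq J}\Big|\mu(I)-\frac{|I|}v\mu(J)\Big|,
\]
where $I,J$ are intervals of the form $(s,t]$. We omit the subscript when $v=1$. In this notation a function $f\ge0$ stands for the measure $f(t)\dee t$, and an integer $n$ stands for $\sum_{d|n}\delta_{\log d}$. Products of coprime integers correspond to convolutions. The \emph{subset sum measure} of $a_1,\dots,a_N$ is $(\delta_0+\delta_{a_1})*\dots*(\delta_0+\delta_{a_N})$.

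Given $\alpha>0$, let $\nu_p$ be independent random variables with $\P(\nu_p\ge j)=p^{-j\alpha}$ for $j=0,1,\dots$. Put $\bn_{\le z}\coloneqq\prod_{p\le z}p^{\nu_p}$, and define $\bn_{(w,z]}$ similarly. With $\zeta(\alpha,z)\coloneqq\prod_{p\le z}(1-p^{-\alpha})^{-1}$, we have
\[
\P(\bn_{\le z}=n)=\frac{n^{-\alpha}}{\zeta(\alpha,z)}\quad\text{for $z$-friable }n,\qquad \E\tau(\bn_{\le z})=\zeta(\alpha,z).
\]
We take $\alpha=1$ when no other value is mentioned.

\section{Methods of proof}

We compare windows of neighbouring lengths. Lemma \ref{window}(ii) below gives, for dyadic $V'\le V$,
\begin{equation}\label{eq:tele}
0\le\frac{\Delta_{V'}(n)}{V'}-\frac{\Delta_V(n)}V\le2\sum_{\substack{V'<v\le V\\ v\text{ dyadic}}}\frac{\nabla_v(n)}v .
\end{equation}
The mean of $\Delta$ is carried by very rare integers, but the mean of $\nabla$ is not. Indeed, we show in Section \ref{sec:moment} that $\nabla$ has a moment of order $10/9$ of size $T^{O(1)}$. The starting point is the moment recursion of \cite{T85,KT}, which we apply to all moments at once through an exponential Orlicz norm. The quantity $W$ that appears there is the analogue of $\max_w\tau(n_{\le w})/\Log w$, whose role was identified in \cite{KT}. Fourier transforms, which give the saving for $\nabla$, were used in this problem in \cite{hooley,BT}.

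It then suffices to bound $\Delta$ outside an event of probability $e^{-c\ell^2}$. We do this in Section \ref{sec:cluster} by arranging the divisors in a window into a binary tree. At each node we use the observation of Erd\H os and Hall \cite{EH} that $j$ primes produce only $3^j$ ratios of divisors. Binary branching also underlies the lower bound of \cite{FGK}, and our Poisson model is a continuous form of the logarithmic random set studied there. The outcome is that each term on the right of \eqref{eq:tele} has mean $O(T^{2/5})$.

For friable integers, the long windows are governed by a Gaussian law, which produces the second term of \eqref{eq:main}. Gaussian laws for divisors of friable integers are due to Drappeau \cite{D} and Drappeau--Tenenbaum \cite{DT}; Section \ref{sec:gauss} proves the local, weighted form that we need. Finally we must show that the many large prime factors of a friable integer do not inflate the first term. This is done in Section \ref{sec:large}, using two numerical facts. As $\log7<2$, a window typically involves at most two divisors of the large part of $n$. As $\log3>1$, the method of Maier and Tenenbaum \cite{MT} shows that the gain from such a pair is also available to an ordinary random integer of slightly larger size. That gain is small because the mean of $\Delta$ varies slowly.

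\section{Basic estimates}

\begin{lemma}[Changing the window]\label{window}
Let $\mu,\nu$ be finite positive measures and let $v>0$.
\begin{itemize}
\item[(i)] We have $\nabla_v(\mu)\le\Delta_v(\mu)$, $\Delta_v(\mu*\nu)\le\nu(\R)\Delta_v(\mu)$ and $\nabla_v(\mu*\nu)\le\nu(\R)\nabla_v(\mu)$.
\item[(ii)] If $v'\ge v$, then $\nabla_v(\mu)\le2\nabla_{v'}(\mu)$ and $|\Delta_v(\mu)-\frac v{v'}\Delta_{v'}(\mu)|\le\nabla_{v'}(\mu)$.
\item[(iii)] If $|J|=v$, then $\mu(J+h)-\mu(J)\ll(1+|h|/v)\nabla_v(\mu)$. Hence, if $\nu$ is supported on $[0,h]$,
\[
\Delta_v(\mu*\nu)=\nu(\R)\big(\Delta_v(\mu)+O((1+h/v)\nabla_v(\mu))\big).
\]
\item[(iv)] If $\mu$ is discrete and $\mu'$ is obtained by moving each of its point masses by at most $\eps v$, then
\[
|\Delta_v(\mu')-\Delta_v(\mu)|+\nabla_v(\mu')\ll\nabla_v(\mu)+\eps\Delta_v(\mu).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate. For (ii), place an interval of length $v$ inside one of length $v'$. For (iii), if $|h|\le v/2$ then $J$ and $J+h$ share an interval of length $v/2$, so their measures differ by at most $4\nabla_v(\mu)$; now iterate. For (iv), any interval $I$ satisfies $|\mu'(I)-\mu(I)|\le2\Delta_{3\eps v}(\mu)$. This is $\ll\nabla_v(\mu)+\eps\Delta_v(\mu)$, by (ii) if $3\eps\le1$ and trivially otherwise.
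\end{proof}

The next lemma is a variant of a standard device; compare \cite[Theorem 61]{HT-book} and \cite[Section 4]{MTW}. Call $F\ge0$ \emph{admissible} if, for some fixed $C$,
\[
F(p^\nu m)\le C\nu^Cp^{(\nu-1)/10}F(m)\qquad(p\nmid m,\ \nu\ge1).
\]
The functions $\tau$, $\Delta_v$, $\nabla_v$ are admissible uniformly in $v$, and a product of two admissible functions is admissible.

\begin{lemma}[Passing to independent primes]\label{transfer}
If $F$ is admissible and $9/10\le\alpha\le1$, then in the model with parameter $\alpha$,
\[
\sum_{n\in\CS(x,y)}F(n)\ll\frac{x^\alpha y^{1-\alpha}\zeta(\alpha,y)}{\log x}\,\E F(\bn_{\le y}).
\]
For $\alpha=1$ the right side is $\ll x\,\E F(\bn_{\le y})$.
\end{lemma}

\begin{proof}
Write $\log x=\log(x/n)+\sum_{p^\nu\|n}\log p^\nu$. Then
\[
(\log x)\sum_{n\in\CS(x,y)}F(n)\ll\sum_{m\in\CS(x,y)}F(m)\bigg(\log\frac xm+\sum_{\substack{p\le y\\ p^\nu\le x/m}}\nu^Cp^{(\nu-1)/10}\log p^\nu\bigg).
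\]
The bracket is $\ll\min\{x/m,y\}+(x/m)^{7/10}\ll(x/m)^\alpha y^{1-\alpha}$.
\end{proof}

\section{The key moment estimate}\label{sec:moment}

\begin{lemma}[Random convolutions]\label{orlicz}
Let $a_1,\dots,a_N$ be independent real random variables with densities bounded by $Q_1,\dots,Q_N$, and let $\mu$ be their subset sum measure. If $f\ge0$ is bounded and integrable, then
\[
\|\Delta(f*\mu)\|\ll\log\big(2+2^N\|f\|_1\big)\Big(1+\|f\|_\infty+\|f\|_1\sum_{i\le N}2^iQ_i\Big).
\]
\end{lemma}

\begin{proof}
We may assume $\|f\|_1>0$. For bounded $g\ge0$ with $0<\|g\|_1<\infty$, put
\[
\Theta_g(A)\coloneqq\frac A{\|g\|_1}\int_\R\Big(e^{g/A}-1-\frac gA\Big).
\]
The power series shows that $A\Theta_g(A)$ is non-increasing and that $\Theta_g(\|g\|_\infty)\le e-2$. So the equation $\Theta_g(A)=1$ has a unique solution $A(g)$, and $A(g)\le\|g\|_\infty$.

Let $A=A(g)$ and $G=e^{g/A}-1$, so that $\|G\|_1=2\|g\|_1/A$. Let $g'=g+g(\cdot-a)$. Since $e^{g'/A}=(1+G)(1+G(\cdot-a))$,
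\[
\Theta_{g'}(A)=1+\frac A{2\|g\|_1}\int_\R G(t)G(t-a)\dee t .
\]
Hence $A\le A(g')\le A\Theta_{g'}(A)$. If $a$ has density at most $Q$, the last integral has mean at most $Q\|G\|_1^2$, and therefore
\[
\E\big(A(g')-A\big)\le2Q\|g\|_1 .
\]
Convexity gives $\int(e^{g'/2A}-1)\le\|G\|_1$. This says that $\Theta_{g'}(2A)\le1$, so $A(g')\le2A$.

Now let $g_0=f$, $g_i=g_{i-1}+g_{i-1}(\cdot-a_i)$ and $A_i=A(g_i)$. We have $A_i^2-A_{i-1}^2\le3A_{i-1}(A_i-A_{i-1})$. Conditioning on $a_1,\dots,a_{i-1}$ gives
\[
\E A_i^2\le\E A_{i-1}^2+3\cdot2^iQ_i\|f\|_1\,\E A_{i-1}.
\]
It follows that $\|A_N\|\le\|f\|_\infty+\frac32\|f\|_1\sum_i2^iQ_i$. Finally, Jensen's inequality on a unit interval gives
\[
\Delta(g_N)\le A_N\log\big(1+2\|g_N\|_1/A_N\big)\le(A_N+1)\log\big(1+2^{N+1}\|f\|_1\big),
\]
because $A\log(1+b/A)$ increases with $A$ for $b>0$.
\end{proof}

\begin{lemma}[A saving for the discrepancy]\label{quenched}
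Let $\Lambda\ge1$ and $1=s_0\le s_1\le\dots\le s_N$. Let $a_i\in[0,s_i]$ be independent, with densities at most $\Lambda/s_i$ and characteristic functions $\phi_i$. Let $\mu$ be their subset sum measure, and put
\[
W\coloneqq\max_{0\le i\le N}\frac{2^i}{s_i},\qquad
\Xi\coloneqq1+\int_\R\min\{\xi^2,\xi^{-2}\}\prod_{i\le N}\big(1+|\phi_i(\xi)|\big)\dee\xi .
\]
Then $\|\Delta(\mu)\|\ll\Lambda(N+1)^2W$ and $\|\nabla(\mu)\|\ll\Lambda(N+1)^3\,\Xi^{1/5}W^{4/5}$.
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{orlicz} with $f=1_{[-1,1]}$. It implies the second if $\Xi>W$, so assume $\Xi\le W$. Put $B=\Xi^{1/5}W^{4/5}$ and $W_i=2^i/s_i$, and let $k$ be minimal with $W_k\ge B$. Since $W_0=1$ and $W_{i+1}\le2W_i$, we have $\max_{i\le k}W_i\le2B$. Write $\mu=\mu'*\mu''$, where $\mu'$ is formed from $a_1,\dots,a_k$.

For a measure $\nu$, define
\[
g_{\nu,h}(t)\coloneqq\nu((t,t+h])-\tfrac h2\nu((t,t+2]),\qquad f_\nu(t)\coloneqq\sup_{0\le h\le2}|g_{\nu,h}(t)| .
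\]
If $I\subseteq J\subseteq(t,t+2]$ and $|J|=1$, then $|\nu(I)-|I|\nu(J)|\le4f_\nu(t)$. For given $J$, this holds for a unit interval of values of $t$. Writing $f=f_{\mu'}$, we deduce that
\[
\nabla(\mu)\le4\Delta(f_\mu)\le4\Delta(f*\mu'').
\]
Clearly $\|f\|_1\le2^{k+1}$ and $\|f\|_\infty\le2\Delta(\mu')$, while $\|\Delta(\mu')\|\ll\Lambda(N+1)^2B$ by the first bound.

We can do better for $\|f\|_1$. The function $g_{\mu',h}$ is the convolution of $\mu'$ with $1_{[-h,0)}-\frac h21_{[-2,0)}$, whose Fourier transform is $\ll\min\{|\xi|,1/|\xi|\}$. Also $\E|\widehat{\mu'}(\xi)|^2\le2^k\prod_i(1+|\phi_i(\xi)|)$. The support of $g_{\mu',h}$ lies in an interval of length $ks_k+2$. By Cauchy--Schwarz and Plancherel,
\[
\E\|g_{\mu',h}\|_1^2\ll(k+1)s_k2^k\Xi\le(N+1)4^k\,\Xi/B .
\]
For any integer $K\ge1$, monotonicity of $\mu'((t,t+h])$ in $h$ gives
\[
f(t)\le\frac{\mu'((t,t+2])}K+\sum_{1\le j\le K}|g_{\mu',2j/K}(t)| .
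\]
With $K=\lceil(B/\Xi)^{1/4}\rceil$ we obtain
\[
\big(\E\|f\|_1^2\big)^{1/2}\ll(N+1)2^k(\Xi/B)^{1/4}=(N+1)2^kB/W .
\]
Now condition on $a_1,\dots,a_k$ and apply Lemma \ref{orlicz} to $f*\mu''$. The logarithm there is $O(N+1)$, and the sum is $\sum_{i>k}2^{i-k}\Lambda/s_i\le\Lambda N2^{-k}W$. The second bound follows.
\end{proof}

\begin{proposition}[Key moment estimate]\label{poisson}
Let $S\ge1$ and $Y=e^S$, and let $\lambda:(1,Y]\to[1,\Lambda]$ be non-decreasing. Consider a Poisson process on $(1,Y]$ of intensity $\lambda(a)\dee a/a$, with $N$ points and subset sum measure $\mu$. Put $H\coloneqq\exp\int_1^Y(\lambda(a)-1)\dee a/a$. Then
\begin{itemize}
\item[(i)] $\E\big[(N+1)\Delta(\mu)\big]\ll(\Lambda S)^{O(1)}H$;
\item[(ii)] $\E\nabla(\mu)\ll(\Lambda S)^{O(1)}H\big(H^{-1/10}+Y^{-1/5}\big)$;
\item[(iii)] if $\lambda=1$, then $\E\nabla(\mu)^{10/9}\ll S^{O(1)}$.
\end{itemize}
\end{proposition}

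\begin{proof}
Divide $(1,Y]$ into $\lceil S\rceil$ blocks of equal logarithmic length, and condition on the number of points in each. List the points block by block, in random order within a block. They are then independent. If $s_i$ is the right endpoint of the block of $a_i$, the density of $a_i$ has supremum and total variation $O(\Lambda/s_i)$. So Lemma \ref{quenched} applies, and
\[
|\phi_i(\xi)|\le\psi_\xi(a_i),\qquad\psi_\xi(a)\coloneqq\min\{1,C\Lambda/(|\xi|a)\}.
\]

Let $N(s)$ be the number of points up to $s$, and put $Z(s)\coloneqq\E2^{N(s)}=e^{\E N(s)}$. Then $Z(s)\le sH$ for $s\ge1$. As $\lambda$ is non-decreasing, we also have $Z(s)\le(1+s)H^{1/2}$ for $0<s\le\sqrt Y$. Weighting the process by $2^{N(s)}/Z(s)$ doubles its intensity on $(1,s]$. Since $W\le1+\sum_s2^{N(s)}/s$, where $s$ runs over the right endpoints, we get
\[
\E\big[(N+1)^4W\big]\ll(\Lambda S)^5H .
\]
This proves (i). Next,
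\[
\E\prod_i\big(1+\psi_\xi(a_i)\big)=\exp\int_1^Y\psi_\xi(a)\lambda(a)\frac{\dee a}a\ll Z(\Lambda^2/|\xi|).
\]
Splitting the integral in $\Xi$ at $|\xi|=\Lambda^2/\sqrt Y$ gives $\E\Xi\ll\Lambda^2H^{1/2}+\Lambda^6H/Y$. H\"older's inequality now yields (ii).

If $\lambda=1$, the same formula gives $\E\prod_i(1+\psi_\xi(a_i))^2\ll(1+1/|\xi|)^3$. Hence $\|\Xi\|\ll1$ by Minkowski's inequality, and
\[
\E\nabla(\mu)^{10/9}\ll\E\big[(N+1)^{10/3}\,\Xi^{2/9}W^{8/9}\big]\le(\E\Xi^2)^{1/9}\big(\E[(N+1)^4W]\big)^{8/9}\ll S^{O(1)}.\qedhere
\]
\end{proof}

\section{Control on clusters}\label{sec:cluster}

In this section $\CA$ is a Poisson process on $(1,\infty)$ of intensity $\dee a/a$, and $\mu_S$ is the subset sum measure of $\CA\cap(1,e^S]$. The \emph{blocks} are the intervals $(e^{j-1},e^j]$. When we condition on the number of points in each block, we list the points as in the last proof.

\begin{proposition}[Size of clusters]\label{cluster}
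There is an absolute constant $0<\theta<2/5$ with the following property. Let $1\le S\le2T$ and $S_0=\min\{S,\lceil\ell^2\rceil\}$. With probability $1-O(e^{-c\ell^2})$, we have
\[
\Delta(\mu_S)\le CT^\theta\Delta(\mu_{S_0}).
\]
\end{proposition}

\begin{proof}
We may assume that $S_0=\lceil\ell^2\rceil$ and, by monotonicity, replace $S$ by $\lceil2T\rceil$. Put $\eps=10^{-5}$. By Chernoff's inequality, with probability $1-O(e^{-c\ell^2})$ the number of points up to $e^j$ lies in $[j/2,(1+\eps)j]$ for every integer $j\ge S_0$. Condition on block counts with this property. Let $\ba=(a_1,\dots,a_N)$ list the points up to $e^S$, and let $i_0$ be the number of points up to $e^{S_0}$. Then $N\le3T$ and $i_0\ge\ell^2/2$. For $i>i_0$, the density of $a_i$ is at most $e^{-(1-\eps)i}$.

A \emph{cluster} is a non-empty set $X\subseteq\{0,1\}^N$ such that any two distinct $\be,\be'\in X$ satisfy $|(\be-\be')\cdot\ba|\le1$ and differ in a coordinate beyond $i_0$. Group the vectors $\be$ with $\be\cdot\ba$ in a given unit interval according to their coordinates beyond $i_0$. Each group has at most $\Delta(\mu_{S_0})$ members, and a set of representatives is a cluster. So it suffices to show that all clusters have size $O(N^\theta)$, with the stated probability.

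For a singleton $X$, put $s(X)=U(X)=1$. For a larger cluster, let $s(X)>i_0$ be the last coordinate that is not constant on $X$. This coordinate splits $X$ into two clusters $X_1,X_2$, and we put
\[
U(X)\coloneqq s(X)+U(X_1)+U(X_2).
\]
Identify $\{0,1\}^r$ with the vectors that vanish beyond the coordinate $r$. If $r\ge s(X)$, then truncating the elements of $X$ to $\{0,1\}^r$ gives a cluster with the same value of $U$. Let $\CC_r(U)$ be the union of the clusters $X\subseteq\{0,1\}^r$ with $U(X)=U$. It depends only on $a_1,\dots,a_r$.

\medskip
\emph{Step 1: counting coincidences.} For $1\le r<s\le N$ with $s>i_0$, let $R(s,r,U_1,U_2)$ count the triples $(\be_1,\be_2,\bff)$ with the following properties: $\be_i\in\CC_r(U_i)$; the vector $\bff\in\{0,\pm1\}^N$ is supported on $(r,s]$ and has $f_s\ne0$; and $|(\be_1-\be_2+\bff)\cdot\ba|\le1$. Condition on $a_1,\dots,a_{s-1}$ and apply Markov's inequality. Outside an event of probability $4e^{-\eps s}$,
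\begin{equation}\label{eq:R}
R(s,r,U_1,U_2)\le e^{-(1-2\eps)s}\,3^{s-1-r}\,|\CC_r(U_1)|\,|\CC_r(U_2)| .
\end{equation}
Discarding an event of probability $O(N^4e^{-\eps i_0})$, we may assume \eqref{eq:R} for all such $r,s$ and all $U_1,U_2\le3N$. The rest of the proof is deterministic.

\medskip
\emph{Step 2: the size of $\CC_j(U)$.} Put $\gamma=1-\log2-3\eps$. We claim that
\begin{equation}\label{eq:C}
|\CC_j(U)|\le2^{j+1}e^{-\gamma U}\qquad(1\le j\le N,\ U\ge1).
\end{equation}
Note that \eqref{eq:C} forces $\CC_j(U)$ to be empty for $U>3N$. The claim is trivial for $U=1$, and we argue by induction on $j$. Let $U>1$, and let $\be$ lie in a cluster $X\subseteq\{0,1\}^j$ with $U(X)=U$. Put $s=s(X)$, and choose $\be'$ in the half of $X$ that does not contain $\be$. The truncations of $\be,\be'$ and the sign $e_s-e_s'$ give a triple counted by some $R(s,s-1,U_1,U_2)$ with $s+U_1+U_2=U$. This triple determines the first $s$ coordinates of $\be$. By \eqref{eq:R} and the induction hypothesis,
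\[
|\CC_j(U)|\le\sum_{i_0<s\le j}\ \sum_{U_1\le3N}2^{j-s}e^{-(1-2\eps)s}4^se^{-\gamma(U-s)}\le3N^2e^{-\eps i_0}\,2^je^{-\gamma U}.
\]
This proves \eqref{eq:C}, since $T$ is large.

\medskip
\emph{Step 3: an inequality at each node.} Let $X$ be a cluster with halves $X_1,X_2$. Write $s,U$ for $s(X),U(X)$ and $s_i,U_i$ for $s(X_i),U(X_i)$, and number the halves so that $s_1\ge s_2$. Then $R(s,s_1,U_1,U_2)\ge1$. By \eqref{eq:R} and \eqref{eq:C},
\[
\gamma(U_1+U_2)\le(\log3-1+3\eps)s+s_1\log(4/3).
\]
We have $\gamma>0.3068$, $0.0986<\log3-1+3\eps<0.0987$ and $\log(4/3)<0.2877$. Hence
\[
s\ge3.1(U_1+U_2)-3s_1 .
\]
In terms of $U^*\coloneqq4.1U-3s$ and $U_1^*\coloneqq4.1U_1-3s_1$, this gives
\begin{equation}\label{eq:rec}
U\ge U_1^*+4.1U_2,\qquad U^*\ge1.1U_1^*+3U_1+7.51U_2 .
\end{equation}

\medskip
\emph{Step 4: solving the recursion.} Numerically,
\[
2.2^{-2/3}+4.1^{-2/3}<0.982,\qquad(2.2/5.42)^{2/3}+(2.2/7.51)^{2/3}<0.99 .
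\]
Choose $q>5/2$ such that both sums remain below $1$ when $2/3$ is replaced by $1/(q-1)$. H\"older's inequality gives, for $k_1,k_2\ge0$,
\[
2.2k_1^q+4.1k_2^q\ge(k_1+k_2)^q,\qquad5.42k_1^q+7.51k_2^q\ge2.2(k_1+k_2)^q .
\]
By \eqref{eq:rec} and induction on $|X|$, every cluster therefore satisfies
\[
2U\ge|X|^q\qquad\text{and}\qquad2U^*\ge2.2|X|^q ;
\]
for singletons this holds because $U=1$ and $U^*=1.1$. Since $U\le3N$, we conclude that $|X|\le(6N)^{1/q}$. Take $\theta=1/q$.
\end{proof}

We fix this $\theta$ from now on, and put $\CF(S)\coloneqq\E\Delta(\mu_S)$.

\begin{corollary}[Slow variation]\label{slow}
For $S,S_0$ as above,
\begin{equation}\label{eq:nabla}
\nabla(\mu_S)\le CT^\theta\Delta(\mu_{S_0})+\CR',\qquad\text{where }\CR'\ge0,\quad\E\CR'\ll T^{-2}.
\end{equation}
Moreover $\E\nabla(\mu_S)\lessapprox T^\theta$ and $0\le\CF(S+1)-\CF(S)\lessapprox T^\theta$.
\end{corollary}

\begin{proof}
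Let $\CR'$ equal $\nabla(\mu_S)$ on the exceptional event of Proposition \ref{cluster}, and $0$ elsewhere. H\"older's inequality and Proposition \ref{poisson}(iii) give $\E\CR'\ll T^{O(1)}e^{-c\ell^2}$. Proposition \ref{poisson}(i) gives $\E\Delta(\mu_{S_0})\lessapprox1$. This proves the first two claims.

Write $\mu_{S+1}=\mu_1*\mu'$. Then $\mu'$ is independent of $\mu_1$, and has the law of $\mu_S$ dilated by the factor $e$. By Lemma \ref{window},
\[
\Delta(\mu_{S+1})\le\mu_1(\R)\big(\Delta_e(\mu')/e+\nabla_e(\mu')\big).
\]
As $\E\mu_1(\R)=e$, we get $\CF(S+1)\le\CF(S)+e\,\E\nabla(\mu_S)$.
\end{proof}

We also need a result in the opposite direction, in the spirit of \cite{MT}.

\begin{lemma}[Signed sums hit small sets]\label{hit}
Let $L$ be a large integer, and let $E\subseteq[-e^L,e^L]$ have measure $|E|\ge e^{-L/30}$. With probability $\gg1$, there are two distinct subsets of $\CA\cap(1,e^{2L}]$ whose sums differ by an element of $E$.
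\end{lemma}

\begin{proof}
By the law of large numbers, with probability at least $1/2$ the number of points in $(e^{L-j},e^L]$ lies in $[0.95j-C,2j+C]$ for all $0\le j\le L$. Condition on such block counts, and let $\ba=(a_1,\dots,a_N)$ list the points up to $e^L$. Their sum is $O(e^L)$. Put
\[
h\coloneqq3^{-N}\sum_{\bff\in\{0,\pm1\}^N}1_{E+\bff\cdot\ba},
\]
so that $\|h\|_1=|E|$. A proportion at most $3^{i-N}$ of the pairs $\bff,\bff'$ last differ at the coordinate $i$. For these pairs $(\bff-\bff')\cdot\ba$ has density $O(1/s_i)$, where $s_i$ is the right endpoint of the block of $a_i$. Since $0.95\log3>1+1/30$,
\[
\E\|h\|_2^2\ll3^{-N}|E|+|E|^2\sum_{i\le N}\frac{3^{i-N}}{s_i}\ll3^{-0.95L}|E|+|E|^2\sum_{j\ge0}3^{-0.95j}e^{j-L}\ll e^{-L}|E|^2 .
\]
By Markov's inequality and Cauchy--Schwarz, with probability $\gg1$ the set $E'=\{h>0\}$ has measure $\gg e^L$. It lies in $[-C'e^L,C'e^L]$ for an absolute constant $C'$. Independently, with probability $\gg1$, the interval $(e^L,(4C'+1)e^L]$ contains exactly two points of $\CA$. Their difference, taken in random order, has density $\gg e^{-L}$ on $[-C'e^L,C'e^L]$. So it lies in $E'$ with probability $\gg1$, which gives the required subsets.
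\end{proof}

\section{Returning to the primes}\label{sec:primes}

Let $b(t)\coloneqq\exp(\sum_{p\le t}1/p-B)$, where $B$ is Mertens' constant. The prime number theorem gives $b(t)=\log t+O(e^{-c\sqrt{\log t}})$. On each interval $I_p\coloneqq(b(p-1),b(p)]$ take a Poisson process of intensity $p^{1-\alpha}\dee a/a$. Its number $N_p$ of points has mean $p^{-\alpha}$. Independently for each $p$, couple this process with $\nu_p$ so that $\nu_p=N_p\le1$ outside an event $\CB_p$ of probability $O(p^{-2\alpha})$. For $9/10\le\alpha\le1$ we then have
\begin{equation}\label{eq:Bp}
\E\big[(\nu_p+1+2^{N_p})1_{\CB_p}\big]\ll p^{-2\alpha}.
\end{equation}
For $v\ge1$ we put $w(v)\coloneqq\exp(v+\ell^{20})$.

\begin{lemma}[Coupling]\label{couple}
Suppose that $9/10\le\alpha\le1$, $T/2\le\log\log z\le2T$, $z^{1-\alpha}\le T^4$ and $1\le v\le\frac14\log z$. Put $w=w(v)$ and $n_0=\bn_{\le w}$. Divide the Poisson points in $(b(w),b(z)]$ by $b(w)$, and let $\mu$ be their subset sum measure. It is as in Proposition \ref{poisson}, with
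\[
Y=\frac{b(z)}{b(w)},\qquad\Lambda=z^{1-\alpha},\qquad H=\exp\sum_{w<p\le z}\big(p^{-\alpha}-p^{-1}\big).
\]
There is a random variable $\CR\ge0$ with $\E\CR\ll e^{-\ell^9}H$ such that $(\mu,\CR)$ is independent of $n_0$ and
\begin{align}
\nabla_v(\bn_{\le z})&\ll\tau(n_0)\big(\nabla(\mu)+\CR\big),\label{eq:c1}\\
\Delta_v(\bn_{\le z})&=\frac{v\,\tau(n_0)}{b(w)}\Delta(\mu)+O\Big(\tau(n_0)\Big(1+\frac{\log n_0}{\log w}\Big)\big(\nabla(\mu)+\CR\big)\Big).\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
Put $n=\bn_{(w,z]}$ and $v'=b(w)\ge v$. If no $\CB_p$ with $w<p\le z$ occurs, the logarithms of the prime factors of $n$ match the $N$ Poisson points to within $O(e^{-c\ell^{10}})$. By Lemma \ref{window}(iv), in all cases
\begin{equation}\label{eq:c0}
|\Delta_{v'}(n)-\Delta(\mu)|+\nabla_{v'}(n)\ll\nabla(\mu)+\CR,
\end{equation}
where
\[
\CR\coloneqq Ne^{-c\ell^{10}}\Delta(\mu)+\big(\Delta_{v'}(n)+\Delta(\mu)\big)\sum_{w<p\le z}1_{\CB_p}.
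\]
To bound the mean of the term with index $p$, remove the contribution of $p$ by Lemma \ref{window}(i), and use independence and \eqref{eq:Bp}. With Proposition \ref{poisson}(i), this gives
\[
\E\CR\ll T^{O(1)}e^{-c\ell^{10}}H+w^{-1/2}\,\E\Delta_{v'}(n).
\]
By \eqref{eq:c0}, $\E\Delta_{v'}(n)\ll T^{O(1)}H+\E\CR$. All these means are finite, so $\E\CR\ll e^{-\ell^9}H$. Now \eqref{eq:c1} and \eqref{eq:c2} follow from \eqref{eq:c0} and Lemma \ref{window}(i)--(iii).
\end{proof}

\begin{proposition}[Estimates in the independent model]\label{model}
Let $\alpha=1$ and $\cD(z)\coloneqq\E\Delta(\bn_{\le z})$. Suppose that $T/2\le\log\log z\le\log\log z'\le2T$ and $1\le v\le\frac14\log z$. Then
\begin{itemize}
\item[(i)] $\E\nabla_v(\bn_{\le z})\lessapprox vT^\theta$;
\item[(ii)] $\cD(z)\lessapprox T^{1+\theta}$ and $\cD(z')-\cD(z)\lessapprox T^\theta\big(1+\log\frac{\log z'}{\log z}\big)$;
\item[(iii)] $\E\Delta_v(\bn_{\le z})\lessapprox v\big(\log\frac{\log z}v\big)^{O(1)}$;
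\item[(iv)] if an event $\CB$ is determined by $\bn_{(w(v),z]}$, then
\[
\E\big[\nabla_v(\bn_{\le z})1_{\CB}\big]\ll vT^{O(1)}\big(\P(\CB)^{1/10}+e^{-\ell^9}\big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Mertens' estimates give $\E[\tau(n_0)(1+\log n_0/\log w)]\ll\log w\lessapprox v$. So (i) follows from \eqref{eq:c1} and Corollary \ref{slow}, and (iii) from \eqref{eq:c2} and Proposition \ref{poisson}(i). Part (iv) follows from \eqref{eq:c1}, H\"older's inequality and Proposition \ref{poisson}(iii). Finally, \eqref{eq:c2} with $v=1$ and $w=w(1)$ gives
\[
\cD(z)=\frac{\zeta(1,w)}{b(w)}\,\CF\Big(\log\frac{b(z)}{b(w)}\Big)+\tO(T^\theta).
\]
The first factor is bounded and does not depend on $z$. As $\CF$ is non-decreasing and $\CF(1)\le e$, Corollary \ref{slow} gives (ii).
\end{proof}

\section{Control on long windows}\label{sec:gauss}

In this section $\ub$ is large. Put
\[
\zeta\coloneqq\zeta(\beta,y),\qquad\sigma_p^2\coloneqq\frac{p^{-\beta}\log^2p}{(1-p^{-\beta})^2},\qquad\sigma^2\coloneqq\sum_{p\le y}\sigma_p^2,\qquad\kappa\coloneqq\log y+\frac1\beta .
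\]
We use the estimates of Hildebrand and Tenenbaum \cite[Theorems 1 and 2, Lemma 13]{HiT} at $\sqrt x$. As $\ub\to\infty$, they give
\[
\Psi(\sqrt x,y)\sim\frac{x^{\beta/2}\zeta}{\beta\sigma\sqrt{2\pi}},\qquad\beta\asymp\frac{\log(1+y/\log x)}{\log y},\qquad\sigma^2\asymp\frac{\log^2x}{\ub},\qquad\frac{y^{1-\beta}-1}{(1-\beta)\log y}\asymp\ub .
\]
In particular $\beta<1$ and
\begin{equation}\label{eq:saddle}
M\sim\frac{x^\beta\zeta^2}{2\pi\beta\sigma^2},\qquad\sigma^2\asymp\ub\kappa^2,\qquad\ub\le y^{1-\beta}\le\ub^2 .
\end{equation}
We also note that $\sigma_p\le\log p/(1-p^{-\beta})\le\kappa$ for $p\le y$.

Call $p\le y$ a \emph{top prime} if $\log(y/p)\le\log y/(2\log\ub)$. Top primes satisfy $p^{1-\beta}\gg\ub$, and the sum of their reciprocals is $\asymp1/\log\ub$. The Euler factor at $2$ is $\gg1/\beta$. Hence
\begin{equation}\label{eq:zeta}
\zeta\gg\beta^{-1}(\log y)e^{c\ub/\log\ub}\gg\kappa\,e^{c\ub/\log\ub}.
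\end{equation}
Our approximation to $\Delta(n)$ will be
\[
G(n)\coloneqq\frac{\tau(n)}{\sigma\sqrt\pi}.
\]

\begin{proposition}[Gaussian windows]\label{gauss}
Let $V$ be the least dyadic number that is at least $e^{-\sqrt{\ub}}\log y$. As $\ub\to\infty$,
\[
\sum_{n\in\CS(x,y)}G(n)\sim M,\qquad\Psi(x,y)\ll e^{-\sqrt{\ub}}M,\qquad\sum_{n\in\CS(x,y)}\Big|\frac{\Delta_V(n)}V-G(n)\Big|=o(M).
\]
\end{proposition}

Saddle-point estimates for the friable sum of $\tau$ are known (compare \cite{D}). We include a proof of the first claim because the third needs the same bounds.

\begin{proof}
We use the following standard consequence of the Beurling--Selberg majorants and minorants. If $\nu$ is a probability measure, $g$ is a bounded probability density, $I$ is an interval of length $v$, and $A\ge1$, then
\begin{equation}\label{eq:smooth}
\frac1v\Big|\nu(I)-\int_Ig\Big|\ll\frac{\|g\|_\infty}A+\int_{|\xi|\le A/v}|\widehat\nu(\xi)-\widehat g(\xi)|\dee\xi .
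\end{equation}
Let $\bbm$ be a random $y$-friable integer with $\P(\bbm=n)=\tau(n)n^{-\beta}\zeta^{-2}$. Then $\log\bbm$ has mean $\log x$, variance $2\sigma^2$ and characteristic function $\phi^2$, where $\phi(\xi)=\zeta(\beta-i\xi,y)/\zeta$. We have
\[
|\phi(\xi)|=\prod_{p\le y}(1+r_p)^{-1/2},\qquad r_p\coloneqq\frac{4p^{-\beta}\sin^2(\frac12\xi\log p)}{(1-p^{-\beta})^2}.
\]

\medskip
\emph{Step 1: decay of $\phi$.} If $|\xi|\le1/\log y$, then $r_p\ge\xi^2\sigma_p^2/2$. By concavity, $\log(1+r_p)\ge\frac{\sigma_p^2}{2\kappa^2}\log(1+\xi^2\kappa^2)$, and so
\[
|\phi(\xi)|\le(1+\xi^2\kappa^2)^{-c\ub}.
\]
For fixed $A$ and $1/\log y\le|\xi|\le A$, we claim that
\begin{equation}\label{eq:three}
|\phi(\xi)|\ll_A\min\Big\{\frac1{|\xi|\log y},\ \Big(\frac{\log y}\kappa\Big)^4,\ e^{-c\ub/(\log\ub)^3}\Big\}.
\end{equation}
The first bound is classical when $\beta$ is replaced by $1$, and this replacement decreases each $r_p$. For the second, at least four of the five primes $p\le11$ satisfy $|\sin(\frac12\xi\log p)|\gg_A1/\log y$, because no two of these sines have a common zero other than $\xi=0$. These primes have $1+r_p\gg_A(\kappa/\log y)^2$. For the third, use $\log(1+r_p)\gg p^{-\beta}\sin^2(\frac12\xi\log p)$. By the prime number theorem with its classical error term, the sum of $p^{-1}\sin^2(\frac12\xi\log p)$ over the top primes is $\gg(\log\ub)^{-3}$ once $\ub$ is large in terms of $A$. This proves \eqref{eq:three}.

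In the range of \eqref{eq:three} we thus have $|\phi|^{1/2}\ll_A\kappa^{-1}(\log y)e^{-c\ub/(\log\ub)^3}$, and the integral of $|\phi|^{3/2}$ is $O_A(1/\log y)$. With $\xi_0\coloneqq\ub^{1/10}/\sigma$, our bounds give
\begin{equation}\label{eq:tail}
\int_{\xi_0\le|\xi|\le A}|\phi(\xi)|^2\dee\xi+\int_{\xi_0\le|\xi|\le A/V}|\phi(\xi)|^{1/2}\dee\xi\ll_A\frac{\exp(-\ub^{1/6})}\sigma .
\end{equation}

\medskip
\emph{Step 2: the sum of $\tau$.} The third derivative of $\log\phi$ is $O(\kappa\sigma^2)$. Hence $\phi(\xi)^2=(1+o(1))x^{i\xi}e^{-\sigma^2\xi^2}$ for $|\xi|\le\xi_0$. By \eqref{eq:smooth} and \eqref{eq:tail}, for each fixed $v>0$ and uniformly in $t$,
\[
\P\big(t<\log(\bbm/x)\le t+v\big)=\frac v{2\sigma\sqrt\pi}\big(e^{-t^2/4\sigma^2}+o(1)\big).
\]
Here $v$ may be taken arbitrarily small. Since $\beta<1$ and $\beta\sigma\to\infty$,
\[
\sum_{n\in\CS(x,y)}\tau(n)=x^\beta\zeta^2\,\E\big[(\bbm/x)^\beta1_{\bbm\le x}\big]\sim\frac{x^\beta\zeta^2}{2\beta\sigma\sqrt\pi}.
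\]
By \eqref{eq:saddle}, this is the first claim.

Next, every admissible $F$ satisfies
\begin{equation}\label{eq:compare}
\sum_{n\in\CS(x,y)}G(n)F(n)\ll\ub^2M\,\E F(\bbm).
\end{equation}
If $\beta\ge9/10$, this follows from Lemma \ref{transfer} with $\alpha=\beta$, applied to $\tau F$, because $\sigma\ll\log x$. If $\beta<9/10$, then $y\le\ub^{20}$, so $\beta\sigma\ll\ub$, and it suffices to insert the factor $(x/n)^\beta\ge1$. Taking $F=1/\tau$ gives $\Psi(x,y)\ll\ub^2\sigma M/\zeta$. With \eqref{eq:zeta}, this proves the second claim.

\medskip
\emph{Step 3: individual integers.} Let $\chi_n$ be the characteristic function of $\log(d/\sqrt n)$, where $d$ is a uniformly chosen divisor of $n$. This variable is a sum of independent symmetric terms, one for each $p^\nu\|n$, with variances $X_p=\nu(\nu+2)(\log p)^2/12$. Put $X=\sum_pX_p$. For $n=\bbm$ the $X_p$ are independent, with
\[
\E X_p=\sigma_p^2/2,\qquad\E X_p^j\ll_j\kappa^{2j-2}\sigma_p^2\quad(j\ge1).
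\]
So the admissible functions
\[
\big(1+|X-\sigma^2/2|/\kappa^2\big)^{40}\qquad\text{and}\qquad1+\sum_p(X_p/\kappa^2)^{20}
\]
have means $O(\ub^{20})$ and $O(\ub)$ at $\bbm$. By \eqref{eq:compare}, we have
\[
|X-\sigma^2/2|\le\kappa^2\ub^{2/3}\qquad\text{and}\qquad\max_pX_p\le\kappa^2\ub^{1/5}
\]
outside a subset of $\CS(x,y)$ on which $G$ has sum $O(M/\ub)$. When both inequalities hold, Taylor expansion gives $\chi_n(\xi)=(1+o(1))e^{-\sigma^2\xi^2/4}$ for $|\xi|\le\xi_0$. For the other $n$ we use $|\chi_n|\le1$ in this range.

For larger $\xi$ we use an exact formula. Writing $q=p^{-\beta}$ and $\vartheta=\frac12\xi\log p$,
\[
\E\chi_{\bbm}(\xi)^2=\prod_{p\le y}\frac{(1-q)^2}{q\sin^2\vartheta}\sum_{j\ge1}\frac{q^j\sin^2(j\vartheta)}j=\prod_{p\le y}\frac{\log(1+r_p)}{r_p}\le|\phi(\xi)|,
\]
where a factor with $r_p=0$ is read as $1$. Hence $\E|\chi_{\bbm}(\xi)|\le|\phi(\xi)|^{1/2}$. The function $n\mapsto|\chi_n(\xi)|$ is admissible uniformly in $\xi$, so \eqref{eq:compare} and \eqref{eq:tail} handle the range $\xi_0\le|\xi|\le A/V$. Altogether, for each fixed $A$,
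\[
\sum_{n\in\CS(x,y)}\tau(n)\int_{|\xi|\le A/V}\big|\chi_n(\xi)-e^{-\sigma^2\xi^2/4}\big|\dee\xi=o(M).
\]
Apply \eqref{eq:smooth} with $v=V=o(\sigma)$ and the centred Gaussian density of variance $\sigma^2/2$, whose maximum is $1/(\sigma\sqrt\pi)$. The sum in the third claim is then $O(M/A)+o(M)$. Let $A\to\infty$.
\end{proof}

\begin{corollary}[Shorter windows]\label{shorter}
Let $y\to\infty$ and let $V'$ be dyadic. Suppose either that $\ub\ge\ell^3$ and $V'=1$, or that $\sqrt\ell\le u\le\ell^3$ and $\log\frac{\log y}{V'}\asymp\ell^8$. Then
\[
\sum_{n\in\CS(x,y)}\Big|\frac{\Delta_{V'}(n)}{V'}-G(n)\Big|=o(M).
\]
\end{corollary}

\begin{proof}
If $\ub\ge T^2$, then $V=1$ and we are done. Otherwise $\ub=u<T^2$, so $y^{1-\beta}\le u^2\le T^4$ and $\beta\ge9/10$. We have $V'\le V$. For dyadic $v\in(V',V]$, apply Lemma \ref{couple} with $\alpha=\beta$ and $z=y$. As $v\le2e^{-\sqrt u}\log y$, we have $(1-\beta)\log w\ll1$. Using \eqref{eq:zeta}, we find that
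\[
\E\tau(n_0)\asymp\log w\lessapprox v,\qquad H\asymp\frac\zeta{\log y}\gg e^{\sqrt u},\qquad Y^{-1}\lessapprox e^{-\sqrt u}.
\]
Also $x^\beta\zeta^2\asymp Mu\log^2y$. So Lemma \ref{transfer}, \eqref{eq:c1} and Proposition \ref{poisson}(ii) give
\[
\sum_{n\in\CS(x,y)}\frac{\nabla_v(n)}v\lessapprox M\Big(u\log\frac{\log y}{V'}\Big)^{O(1)}\big(e^{-\sqrt u/10}+e^{-\ell^9}\big).
\]
There are $O(\log\frac{\log y}{V'})$ values of $v$. Their total is $\ll MT^{O(1)}e^{-\ell^{3/2}/10}$ in the first case and $\ll M\ell^{O(1)}e^{-\ell^{1/4}/10}$ in the second. Both are $o(M)$. Now use \eqref{eq:tele} and Proposition \ref{gauss}.
\end{proof}

\section{Control on the large primes}\label{sec:large}

In this section $u\le\ell^3$ and $\alpha=1$. We use the classical estimate
\begin{equation}\label{eq:dickman}
\Psi(X,y)=X\rho\Big(\frac{\log X}{\log y}\Big)+O\Big(\frac X{\log y}\Big)\qquad(X\ge\sqrt y),
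\end{equation}
together with $|\rho'|\le1$ and $\log(1/\rho(u))\ll u\log2u$; see \cite[Chapter III.5]{T-book}. In particular $\Psi(x,y)\ge xe^{-\ell^4}$. Put $L\coloneqq\lfloor\ell^8\rfloor$, and define $z_0<z<z_1$ by
\[
\log z=e^{-\ell^5}\log y,\qquad\log z_0=e^{-L}\log z,\qquad\log z_1=e^{3L}\log z .
\]
Let $V_0$ be the dyadic number in $(\frac14\log z_0,\frac12\log z_0]$. These parameters depend only on $y$.

We factor $n\in\CS(x,y)$ as $n=km$ with $k=n_{\le z}$, and we write $\bk=\bn_{\le z}$. Call $k$ \emph{regular} if
\[
\log k\le\ell^5\log z\qquad\text{and}\qquad\log k_{\le z_0}\le\ell^5\log z_0 .
\]
Call $n$ regular if $k$ is regular and $\Omega(m)\le\ell^6$. Call $n$ and $k$ \emph{sparse} if $\Omega(k_{(z_0,z]})\le1.01L$, and \emph{dense} otherwise.

\begin{lemma}[The small part]\label{small}
\begin{itemize}
\item[(i)] If $k$ is regular, the number of $n\in\CS(x,y)$ with $n_{\le z}=k$ is $(1+O(e^{-\ell^4}))\Psi(x,y)\,\P(\bk=k)$.
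\item[(ii)] The irregular $n$ contribute $O(\Psi(x,y))$ to $\sum_{n\in\CS(x,y)}\Delta(n)$. The irregular $k$ contribute $O(1)$ to $\E\Delta(\bk)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $X=x/k\ge\sqrt y$ and $\Pi=1/\zeta(1,z)$. Let $\Phi(t)$ count the integers up to $t$ with no prime factor $\le z$. By inclusion--exclusion, the number in question equals
\[
\Pi\,\Psi(X,y)+\sum_q(-1)^{\omega(q)}\big(\Phi(X/q)-\Pi\lfloor X/q\rfloor\big),
\]
where $q\le X$ runs over the square-free integers with no prime factor $\le y$. If $X/q\ge z^{\ell^6}$, the fundamental lemma of the sieve bounds the summand by $O(e^{-\ell^5}\Pi X/q)$, and $\sum_q1/q\ll u$. For the other $q$ we have $q>1$, and the summand is $O(1+\Pi X/q)$. The upper bound sieve shows that there are $O(t/\log y)$ such $q$ up to $t$. They therefore contribute
\[
\ll\frac X{\log y}+\Pi X\,\frac{\ell^6\log z}{\log y}\ll\ell^6e^{-\ell^5}\Pi X .
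\]
By \eqref{eq:dickman}, $\Psi(X,y)/X=\Psi(x,y)/x+O(\ell^5e^{-\ell^5})$. Since $\P(\bk=k)=\Pi/k$ and $\Psi(x,y)\ge xe^{-\ell^4}$, this proves (i).

(ii) Let $g$ be completely multiplicative, with $1\le g(p)\le\min\{e,p^{1/10}\}$. Then $\Delta g$ is admissible. Expand $g(\bn_{\le y})=\prod_p\big(1+(g(p)^{\nu_p}-1)\big)$, and use Lemma \ref{window}(i) and independence in each term. This gives
\begin{align*}
\E\big[\Delta(\bn_{\le y})g(\bn_{\le y})\big]&\le\cD(y)\prod_{p\le y}\Big(1+\E\big[(\nu_p+1)(g(p)^{\nu_p}-1)\big]\Big)\\
&\le\cD(y)\exp\Big(C\sum_{p\le y}\frac{g(p)-1}p\Big).
\end{align*}
Take $g(n)$ to be $k^{1/\log z}$, $(k_{\le z_0})^{1/\log z_0}$ and $e^{\Omega(m)}$ in turn. The last sum is $O(1)$, $O(1)$ and $O(\ell^5)$ respectively. If the corresponding condition of regularity fails, then $g(n)$ exceeds $e^{\ell^5}$, $e^{\ell^5}$ and $e^{\ell^6}$ respectively. Since $\cD(y)\ll T^2$ and $\Delta(\bk)\le\Delta(\bn_{\le y})$, Lemma \ref{transfer} shows that the two contributions are $O(xT^2e^{-\ell^5})$ and $O(T^2e^{-\ell^5})$.
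\end{proof}

For regular $k$, let $\P_k$ be the uniform distribution on the integers $m\le x/k$ whose prime factors all lie in $(z,y]$.

\begin{lemma}[Ratios of large divisors]\label{ratios}
Let $k$ be regular, let $j\in\{1,2\}$, and let $Q$ be a unit cube in $[-3\ell^5\log z,3\ell^5\log z]^j$. Consider the event that $\Omega(m)\le\ell^6$ and $m$ has distinct divisors $d_0,\dots,d_j$ with $(\log(d_i/d_0))_{1\le i\le j}\in Q$. Its probability under $\P_k$ is at most $e^{O(\ell^6)}(\log z)^{-j}$.
\end{lemma}

\begin{proof}
Put $X=x/k$. By Lemma \ref{small}(i), it suffices to show that there are at most $Xe^{O(\ell^6)}(\log z)^{-j-1}$ such $m$. We may assume $m>\sqrt X\ge y^{1/4}$. Write $m=p_1\cdots p_r$ with $p_1\le\dots\le p_r$. There are $e^{O(\ell^6)}$ choices for $r$ and for the subsets of $\{1,\dots,r\}$ that give $d_0,\dots,d_j$. Fix one.

The quantities $\log(d_i/d_0)$ and $\log m$ are then linear forms in $\log p_1,\dots,\log p_r$ with coefficients $0,\pm1$. The first $j$ forms are independent, since no three vertices of a cube are collinear. If $\log m$ were in their span, Cramer's rule would give $\log m\ll\ell^5\log z$, which is false. So the coefficient matrix of all $j+1$ forms has a non-zero minor of order $j+1$.

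Fix the primes outside this minor, and restrict $m$ to a range $(X'/e,X']$. The logarithm of each of the other $j+1$ primes is then confined to an interval of length $O(1)$. The reciprocals of the primes $p>z$ in such a range have sum $O(1/\log z)$. Thus the sum of $1/m$ is
\[
\ll(\log z)^{-j-1}\prod_{z<p\le y}(1-1/p)^{-1}\ll e^{\ell^5}(\log z)^{-j-1}.
\]
Multiply by $X'$ and sum over $X'=X,X/e,X/e^2,\dots$.
\end{proof}

\begin{proposition}[Separating the two terms]\label{separate}
For $u\le\ell^3$,
\[
\sum_{n\in\CS(x,y)}\Delta(n)=\big(\cD(z)+\tO(T^\theta)\big)\Psi(x,y)+\sum_{\substack{n\in\CS(x,y)\\ n\text{ dense}}}\frac{\Delta_{V_0}(n)}{V_0}.
\]
\end{proposition}

\begin{proof}
Both $\Delta(k)$ and $\Delta_{V_0}(n)/V_0$ are at most $\Delta(n)$. By Lemma \ref{small}(ii), we may therefore insert or discard irregular integers freely.

\medskip
\emph{Dense integers.} Chernoff's inequality gives $\P(\bk\text{ dense})\ll e^{-cL}$. For $v\le V_0$ we have $w(v)\le z_0$, so Proposition \ref{model}(iv) gives
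\begin{equation}\label{eq:dense}
\sum_{\substack{v\le V_0\\ v\text{ dyadic}}}\frac1v\,\E\big[\nabla_v(\bk)1_{\bk\text{ dense}}\big]\ll e^{-cL}.
\end{equation}
Regular $n$ satisfy $\nabla_v(n)\le2^{\ell^6}\nabla_v(k)$. By \eqref{eq:tele} and Lemma \ref{small}(i), the sum of $\Delta(n)-\Delta_{V_0}(n)/V_0$ over the dense $n$ is thus $O(\Psi(x,y))$.

Similarly, \eqref{eq:tele}, \eqref{eq:dense} and Proposition \ref{model}(iii) give $\E[\Delta(\bk)1_{\bk\text{ dense}}]\lessapprox1$. Hence the sum of $\Delta(k)$ over the sparse $n$ is $(\cD(z)+\tO(1))\Psi(x,y)$. It remains to prove that
\begin{equation}\label{eq:goal}
\sum_{\substack{n\in\CS(x,y)\\ n\text{ sparse and regular}}}\big(\Delta(n)-\Delta(k)\big)\lessapprox T^\theta\,\Psi(x,y).
\end{equation}

\medskip
\emph{Triples of large divisors.} Fix a sparse regular $k$. We have
\begin{equation}\label{eq:split}
\Delta(km;t)=\sum_{d|m}\Delta(k;t-\log d).
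\end{equation}
Suppose that, for some $t$, the terms of three distinct divisors $d_0,d_1,d_2$ are non-zero. Then there are divisors $e_0,e_1,e_2$ of $k_{(z_0,z]}$ with
\[
|\log(d_i/d_0)-\log(e_0/e_i)|\le1+\ell^5\log z_0\qquad(i=1,2).
\]
Each prime factor of $k_{(z_0,z]}$, counted with multiplicity, can be distributed among $e_0,e_1,e_2$ in eight ways, two of which give the same ratios. So the pair $(e_0/e_1,e_0/e_2)$ takes at most $7^{1.01L}$ values. By Lemma \ref{ratios} with $j=2$, the probability that $km$ is regular and such a triple exists is at most
\[
e^{O(\ell^6)}\,7^{1.01L}\Big(\frac{\log z_0}{\log z}\Big)^2\le e^{-L/50},
\]
because $1.01\log7<1.97$.

\medskip
\emph{Pairs of large divisors.} Define
\[
\Gamma_k(a)\coloneqq\sup_t\big(\Delta(k;t)+\Delta(k;t-a)\big)-\Delta(k)\ge0 .
\]
This function vanishes for $|a|>1+\log k$. By Lemma \ref{window}(iii), it changes by $O(\nabla(k))$ when $a$ changes by at most $2$. Arrange the numbers $\Gamma_k(i)$, $i\in\Z$, in non-increasing order, and let $\Gamma^*(k)$ be the one in position $\lceil e^{-L/50}\log z\rceil$.

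Fewer than $e^{-L/50}\log z$ integers $i$ have $\Gamma_k(i)>\Gamma^*(k)$. Apply Lemma \ref{ratios} with $j=1$ to the corresponding intervals $[i,i+1]$. We find that, outside an event of probability $O(e^{-L/60})$, a regular $km$ has two properties: the sum \eqref{eq:split} never has more than two non-zero terms, and $\Gamma_k(\lfloor\log(d/d')\rfloor)\le\Gamma^*(k)$ for all distinct divisors $d,d'$ of $m$. These imply
\[
\Delta(km)-\Delta(k)\le\Gamma^*(k)+O(\nabla(k)).
\]
On the exceptional event we use $\Delta(km)\le2^{\ell^6}\Delta(k)$, and the contribution to \eqref{eq:goal} is $O(\Psi(x,y))$. By Lemma \ref{small}(i) and Proposition \ref{model}(i), it now suffices to show that
\begin{equation}\label{eq:Gamma}
\E\big[\Gamma^*(\bk)1_{\bk\text{ regular}}\big]\lessapprox T^\theta .
\end{equation}

\medskip
\emph{Comparison with a larger random integer.} Let $k$ be regular, with $\Gamma^*(k)>0$. Let $E$ be the union of the intervals $[i,i+1)$ with $\Gamma_k(i)\ge\Gamma^*(k)$. Then $E/b(z)$ satisfies the hypotheses of Lemma \ref{hit}. In the coupling of Section \ref{sec:primes}, with probability $1-o(1)$ the integer $\bn_{(z,z_1]}$ is square-free and the logarithms of its prime factors match the Poisson points in $(b(z),b(z_1)]$ with total error at most $1$. So, with probability $\gg1$, this integer has distinct divisors $d,d'$ with $\log(d/d')$ within distance $1$ of $E$. In that case
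\[
\Delta(k\,\bn_{(z,z_1]})-\Delta(k)\ge\Gamma_k(\log(d/d'))\ge\Gamma^*(k)-O(\nabla(k)).
\]
The left side is always non-negative. Hence
\[
\Gamma^*(k)\ll\E\Delta(k\,\bn_{(z,z_1]})-\Delta(k)+\nabla(k).
\]
On averaging over $k$, the left side of \eqref{eq:Gamma} is $\ll\cD(z_1)-\cD(z)+\E\nabla(\bk)$. This is $\lessapprox T^\theta$ by Proposition \ref{model}(i) and (ii).
\end{proof}

\section{Closing the argument}

We now prove Theorem \ref{main}. It suffices to treat the limit $y\to\infty$ uniformly in $x\ge y$, and the limit $x\to\infty$ for each fixed $y\ge3$. In the former, the factor $2\pi(y)/(2\pi(y)-1)$ tends to $1$. Recall that $\tO(T^\theta)=O(T^{2/5})$.

\medskip
\emph{The range $u\le\sqrt\ell$.} Here $x\le T^{o(1)}\Psi(x,y)$ by \eqref{eq:dickman}. The last sum in Proposition \ref{separate} is $\lessapprox x$, by Lemma \ref{transfer} and Proposition \ref{model}(iii). Hence
\[
\sum_{n\in\CS(x,y)}\Delta(n)=\big(\cD(z)+\tO(T^\theta)\big)\Psi(x,y).
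\]
The parameter $z$ does not depend on $x$. Taking $x=y$ gives
\begin{equation}\label{eq:DD}
D(y)=\cD(z)+\tO(T^\theta).
\end{equation}
With Proposition \ref{model}(ii), this proves \eqref{eq:75}. Since $\beta\ll1$, we also have $M\ll x\ll T^\theta\Psi(x,y)$. So \eqref{eq:main} holds in this range.

\medskip
\emph{The range $\sqrt\ell\le u\le\ell^3$.} As $\sigma\gg\log y$, Lemma \ref{transfer} and Mertens' theorem give
\[
\sum_{\substack{n\in\CS(x,y)\\ n\text{ sparse}}}G(n)\ll\frac{2^{1.01L}}{\log y}\sum_{n\in\CS(x,y)}\tau(n)2^{-\Omega(n_{(z_0,z]})}\ll2^{1.01L}e^{-L}x\ll\Psi(x,y).
\]
By Proposition \ref{gauss} and Corollary \ref{shorter} with $V'=V_0$, the last sum in Proposition \ref{separate} is therefore $(1+o(1))M+O(\Psi(x,y))$. Together with \eqref{eq:DD}, this gives \eqref{eq:main}.

\medskip
\emph{The range $u\ge\ell^3$.} Here $\ub\ge\ell^3$. Proposition \ref{gauss} and Corollary \ref{shorter} with $V'=1$ show that the left side of \eqref{eq:main} is $(1+o(1))M$. The first term on the right is $\ll T^2e^{-\ell^{3/2}}M=o(M)$.

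\medskip
\emph{Fixed $y\ge3$.} Put $j=\pi(y)\ge2$ and $X=\log x$. Consider a box $\prod_{p\le y}[0,t_p]$ with all $t_p\le X$, and the slab of this box on which the sum of the coordinates lies in an interval of fixed length. The number of points of the lattice $\prod_p(\log p)\Z$ in the slab equals its volume divided by $\prod_p\log p$, up to a uniform error $o(X^{j-1})$. To see this, fix the coordinates with $p\ge5$ and use the equidistribution of the multiples of $\log3$ modulo $\log2$.

A convolution of uniform densities is symmetric and unimodal, so the volume is largest for the central slab. Thus, for $n\in\CS(x,y)$,
\[
\Delta(n)=\#\{(d,d'):dd'=n,\ |\log(d/d')|\le1\}+o(X^{j-1}).
\]
We have $\Psi(e^t,y)\sim c_yt^j$ with $c_y=1/(j!\prod_p\log p)$. The same lattice point count shows that, for fixed $h>0$ and $0\le t\le X-h$, there are $hjc_yt^{j-1}+o(X^{j-1})$ friable integers in $(e^t,e^{t+h}]$. Summing over $n$, we obtain
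\[
\sum_{n\in\CS(x,y)}\Delta(n)\sim2\int_0^{X/2}\big(jc_yt^{j-1}\big)^2\dee t=\frac{2j}{2j-1}\cdot\frac{2j}X\cdot\big(c_y(X/2)^j\big)^2\sim\frac{2j}{2j-1}M,
\]
because $\beta\sim2j/X$. The first term on the right of \eqref{eq:main} is $O_y(X^j)=o(M)$. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{local}}

We may assume that $x$ is large. Take $y=x$ and $\bn=\bn_{\le y}$. The function $\Delta(n)2^{-|\omega(n)-r|}$ is admissible uniformly in $r$. By Lemma \ref{transfer}, it suffices to show that $\E[\Delta(\bn)1_{\omega(\bn)=r}]\lessapprox T^\theta$ uniformly in $r$.

Let $V$ be the largest dyadic number up to $\frac14\log y$. Then $\E\Delta_V(\bn)/V\le\E\tau(\bn)/V\ll1$. In view of \eqref{eq:tele}, it is enough to prove, for dyadic $v\le V$, that
\begin{equation}\label{eq:loc}
\frac1v\,\E\big[\nabla_v(\bn)1_{\omega(\bn)=r}\big]\lessapprox T^{\theta-1/2}\,1_{|r-T-\log v|\le\ell\sqrt T}+T^{-1}.
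\end{equation}
Indeed, there are $O(T)$ values of $v$, and the indicator vanishes for all but $O(\ell\sqrt T)$ of them.

Let $w=w(v)$ and $n_0=\bn_{\le w}$. By \eqref{eq:c1} and \eqref{eq:nabla},
\[
\nabla_v(\bn)\ll\tau(n_0)\big(T^\theta\Delta^*+\CR''\big).
\]
Here $\CR''$ is independent of $n_0$ and has mean $O(T^{-2})$, so its contribution is acceptable. The variable $\Delta^*$ is a copy of $\Delta(\mu_{S_0})$. It depends only on the Poisson points in the intervals $I_p$ with $w<p\le w'$, for some $w'\le y$ with $\log\log w'=\log\log w+O(\ell^2)$. It satisfies $\E\Delta^*\lessapprox1$ and, trivially, $\E(\Delta^*)^2\le e^{O(\ell^2)}$. The event $\omega(\bn_{(w,w']})>\sqrt T$ has probability at most $e^{O(\ell^2)-\sqrt T}$, so by Cauchy--Schwarz we may discard it.

Condition on all the variables attached to the primes in $(w,w']$. Weight the law of $n_0$ by $\tau(n_0)/\E\tau(n_0)$, and recall that $\E\tau(n_0)\lessapprox v$. Under the weighted law, $\omega(n_0)+\omega(\bn_{(w',y]})$ is a sum of independent Bernoulli variables. Their parameters are $2/p-1/p^2$ for $p\le w$ and $1/p$ for $w'<p\le y$. The sum has mean $T+\log v+O(\ell^2)$ and variance $\asymp T$. It therefore takes each value with probability $O(T^{-1/2})$, and it deviates from its mean by more than $\frac12\ell\sqrt T$ with probability $O(e^{-c\ell^2})$. The condition $\omega(\bn)=r$ prescribes a value of this sum within $\sqrt T$ of $r$. This proves \eqref{eq:loc}, and with it Theorem \ref{local}. \qed

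\end{document}
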